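\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem~\ref{t:main}}
\newtheorem*{theoremB}{Theorem~\ref{t:toric}}
\newtheorem*{theoremC}{Theorem~\ref{t:vol}}
\newtheorem*{theoremD}{Theorem~\ref{t:sos}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
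\newcommand{\sF}{\mathcal{F}}
\newcommand{\sW}{\mathcal{W}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Sharp Transfer of Nonnegativity]{Sharp Transfer of Nonnegativity Certificates\\ on Real Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We remove the cohomological hypotheses from the theorem of Blekherman, Sinn,
  Smith, and Velasco on transferring nonnegativity between line bundles on a
  real surface, and we prove converses. The resulting criterion is sharp on
  every toric surface. On every nonsingular surface, transfer between large
  multiples of two big divisors is possible when it raises the volume and
  impossible when it lowers the volume. As an application, we determine the
  optimal degrees of sum-of-squares multipliers for ternary forms of degrees
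  $12$ and $14$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Overview}

\noindent
In 1893, Hilbert~\cite{Hil} proved that every nonnegative ternary form of
degree $2d \geq 4$ becomes a sum of squares after multiplication by a suitable
nonnegative form of degree $2d-4$. Blekherman, Sinn, Smith, and
Velasco~\cite{BSSV} turned this step into a general method: a cohomological
inequality for two divisors on a real surface guarantees that the nonnegative
sections of one have multipliers among the sections of the other. Their
condition is only sufficient, and it comes with several vanishing and
positivity assumptions. In this paper, we ask what actually governs the
existence of such a transfer. We show that one intersection number suffices
to construct it, and that the resulting threshold is asymptotically the true
one on every nonsingular surface.

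\subsection*{Main results}

Throughout, a \emph{surface} is a geometrically-integral projective surface
over $\RR$ whose real points are Zariski dense, and divisors are Cartier
divisors defined over $\RR$. A \emph{multiplier} for $f \in H^0(X,2D)$ is a
nonzero section $g \in H^0(X,2E)$ such that $fg$ is a sum of squares of
elements in $H^0(X,D+E)$. Following \cite{BSSV}, the divisor $E$
\emph{supports multipliers} for $D$ if every nonzero nonnegative section of
$2D$ has a multiplier in $H^0(X,2E)$.

\begin{theoremA}
  Let $D$ be a big and nef divisor on a surface $X$, and assume that $X$ is
  normal or that $D$ is free. Let $E$ be any divisor and let
  $V \subseteq H^0(X,D+E)$ be a nonzero linear subspace satisfying
  \[
    \dim V \geq D \cdot (D+E) + 2 \, .
  \]
  For every nonzero nonnegative $f \in H^0(X,2D)$, there exist a nonzero
  $g \in H^0(X,2E)$ and $a_0, a_1, a_2, a_3 \in V$ such that
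  $fg = a_0^2 + a_1^2 + a_2^2 + a_3^2$. In particular, $E$ supports
  multipliers for $D$.
\end{theoremA}

No cohomology group is required to vanish and $D+E$ need not be ample.
Moreover, four squares suffice, and they may be taken from a prescribed
subspace. On toric surfaces, the inequality becomes a comparison of lattice
points, and the constant $2$ cannot be lowered for any polygon having an
interior lattice point. We write $\#A$ for the number of lattice points in $A$
and $P^{\circ}$ for the interior of $P$.

\begin{theoremB}
  Let $P$ and $Q$ be lattice polytopes in $\RR^2$ with $\dim P = 2$. If
  $\#Q > \#P^{\circ}$, then $Q$ supports multipliers for $P$. If
  $Q \subset P^{\circ}$, then $Q$ does not support multipliers for $P$.
\end{theoremB}

\noindent
In particular, Hilbert's degree $2d-4$ is optimal for every $d$; see
Corollary~\ref{c:hilbert}. Our principal converse makes no assumption on the
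birational type of the surface or on the topology of its real points. Recall
that the \emph{volume} of $D$ is $\vol(D) = \limsup_m 2h^0(X,mD)/m^2$, which
equals $D^2$ when $D$ is nef.

\begin{theoremC}
  Let $D$ and $E$ be big divisors on a nonsingular surface $X$ with
  $\vol(D) \neq \vol(E)$. For all sufficiently large integers $m$, the divisor
  $mE$ supports multipliers for $mD$ if and only if $\vol(E) > \vol(D)$.
\end{theoremC}

Finally, the freedom to choose $V$ allows us to produce multipliers that are
themselves sums of squares, without iterating transfers.

\begin{theoremD}
  If $d \geq 3$, $e \geq 4$, and $3e \geq \binom{d-1}{2}$, then every
  nonnegative ternary form of degree $2d$ has a sum-of-squares multiplier of
  degree $2e$. For ternary forms of degrees $12$ and $14$, the optimal degrees
  of sum-of-squares multipliers are $8$ and $10$ respectively.
\end{theoremD}

Two questions remain unsettled here. We do not prove that the inequality
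$\#Q > \#P^{\circ}$ is necessary for each individual pair of polygons, and we
do not decide whether sum-of-squares multipliers of degree $2d-4$ exist when
$d \geq 8$. The interest of Theorem~\ref{t:sos} lies in the two exact values
rather than in the growth rate.

\subsection*{Relationship with earlier work}

The closest result is \cite[Theorem~4.2]{BSSV}. It assumes that $D$ is free,
$D+E$ is very ample, $h^0(E-D) = h^1(D+E) = h^1(2E) = 0$, and
\begin{equation}
  \label{e:old}
  h^0(D+E) > 1 + \left\lceil
    \frac{h^0(2D+2E) - h^0(2E) - h^0(D+E) - h^1(E-D)}{2} \right\rceil .
\end{equation}
Its proof uses a geometrically-integral general member of $|2D|$, which
requires $D^2 > 0$. Remark~\ref{r:old} shows that Theorem~\ref{t:main} then
implies it. Our proof is different: it constructs the squares from sheaves of
quaternionic ideals rather than bounding the signature of a separating
functional. Such ideals are a classical tool for quadratic forms of rank
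four~\cite{KOS}, and the use of linear series on a curve without real points
goes back to Hilbert; see also \cite{PRSS}.

Blekherman, Smith, and Velasco~\cite{BSV} deformed rational Harnack curves to
show that ternary forms of degree $2d$ may require \emph{sum-of-squares}
multipliers of degree $2d-4$. This rules out arbitrary multipliers of lower
degree only for $d \leq 5$. We use their construction in
Proposition~\ref{p:nodal}; the new point is that it obstructs all multipliers.
The optimal degree of a sum-of-squares multiplier was previously known for
ternary forms of degrees $6$, $8$, and $10$; see \cite{Hil,BSV,BSSV}. Recently,
Coleman and Pasechnik~\cite{CP} determined, in any number of variables, when a
quadratic multiplier suffices. Our treatment of degrees $12$ and $14$ borrows
from Blekherman's analysis of positive functionals by Cayley--Bacharach
relations~\cite{Ble} and from Gale duality~\cite{EP}.

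\subsection*{Structure of the paper}

Section~\ref{s:quat} counts the linear conditions needed to make a sum of four
squares vanish along one more curve. Section~\ref{s:main} applies this count
to the components of the divisor of $f$, one at a time, to prove
Theorem~\ref{t:main}. Section~\ref{s:toric} treats toric surfaces and
constructs the basic obstruction. In Section~\ref{s:vol}, we insert small
copies of this obstruction at many points of an arbitrary surface.
Section~\ref{s:sos} concerns sum-of-squares multipliers and uses the earlier
sections only through Theorem~\ref{t:main} and Corollary~\ref{c:hilbert}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quaternionic Ideals}
\label{s:quat}

\noindent
This section supplies the inductive step for Theorem~\ref{t:main}. The symbols
$h^i$ and $\chi$ refer to dimensions over $\RR$. Degrees and intersection
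numbers are computed after extending scalars to $\CC$, so a nonreal closed
point has degree $2$.

Let $\HH$ be the algebra of Hamilton quaternions and, for a real scheme $Y$,
set $\HH_Y := \sO_Y \otimes_{\RR} \HH$. The \emph{norm} of
$a = a_0 + a_1 \mathbf{i} + a_2 \mathbf{j} + a_3 \mathbf{k}$ is
$\Nm(a) := a \overline{a} = a_0^2 + a_1^2 + a_2^2 + a_3^2$. It is
multiplicative, and it corresponds to the determinant under any isomorphism
with an algebra of $(2 \times 2)$-matrices. All modules are right modules. We
begin with curves.

\begin{lemma}
  \label{l:curve}
  Let $Z$ be a nonsingular integral projective curve over $\RR$ with no real
  points, not necessarily geometrically irreducible. For every integer
  $c \geq 0$, there is an $\HH_Z$-module $\sB$, locally free of rank $2$ over
  $\sO_Z$, such that $h^0(\sB) = 4c$ and $h^1(\sB) = 0$.
\end{lemma}

\begin{proof}
  By a theorem of Witt~\cite{Witt}, $-1$ is a sum of two squares in the
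  function field $\RR(Z)$. Hence, $\RR(Z) \otimes \HH$ is a matrix algebra and
  has a $2$-dimensional right ideal. Its intersection with $\HH_Z$ is a module
  $\sB$ of rank $2$. After twisting by a line bundle, we have $h^1(\sB) = 0$
  and $h^0(\sB) \geq 4c$. The number $h^0(\sB)$ is divisible by $4$ because
  $H^0(\sB)$ is a vector space over $\HH$. If $h^0(\sB) > 4c$, choose a closed
  point $x$ at which some section is nonzero. The fibre of $\sB$ at $x$ has
  dimension $1$ over $\HH$, so the $\HH$-linear evaluation map is surjective.
  Replacing $\sB$ by $\sB(-x)$ therefore lowers $h^0$ by $4$ and preserves the
  vanishing of $h^1$. We repeat this until $h^0(\sB) = 4c$.
\end{proof}

For the rest of this section, $X$ is a nonsingular surface.

\begin{definition}
  Let $G$ be an effective divisor. A coherent right ideal
  $\sF \subseteq \HH_X$ \emph{has norm $G$} if every stalk has the form
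  $u \, \HH_{X,x}$, where $\Nm(u)$ is a local equation for $G$. A
  \emph{block} is either a nonsingular prime divisor with no real points, or
  twice a nonsingular prime divisor with a real point.
\end{definition}

Left multiplication by $u$ has determinant $\Nm(u)^2$. Thus, an ideal $\sF$
having norm $G$ is locally free of rank $4$ with determinant $\sO_X(-2G)$. For
any divisor $M$, the norm of a section of $\sF(M)$ is a section of
$\sO_X(2M-G)$.

\begin{proposition}
  \label{p:step}
  Let $\sF$ have norm $G$, let $B$ be a block with $G \cdot B \geq 0$, and let
  $M$ be a divisor with $M \cdot B \geq 0$. Set $\epsilon := 1$ if
  $G \cdot B = 0$ and $\epsilon := 0$ otherwise. There exists an ideal
  $\sF' \subset \sF$ having norm $G+B$ such that
  \[
    \dim_{\HH} H^0\bigl(\sF(M)\bigr) - \dim_{\HH} H^0\bigl(\sF'(M)\bigr)
    \leq \tfrac{1}{2} M \cdot B + \epsilon \, .
  \]
\end{proposition}

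\begin{proof}
  Set $c := \frac{1}{2} M \cdot B + \epsilon$, which is a nonnegative integer
  for both kinds of blocks.

  Suppose that $B = 2Z$, where $Z$ has a real point and hence infinitely many.
  The ideal $\sF' := \sF(-Z)$ has norm $G+B$. The fibre of $\sF(M)$ at a real
  point has dimension $1$ over $\HH$, so the sections vanishing at $c$ chosen
  real points of $Z$ form a subspace of codimension at most $c$. The norm of
  such a section $a$ is a section of $\sO_X(2M-G)$ with a double zero at each
  chosen point. Since $2c > (2M-G) \cdot Z$, it vanishes on $Z$. Writing
  $a = u \alpha$ locally, this says that $\Nm(\alpha)$ vanishes on $Z$. The
  real points are Zariski dense in $Z$, so $\alpha$ vanishes on $Z$ and $a$ is
  a section of $\sF'(M)$.

  Suppose that $B = Z$ has no real points. Take $\sB$ from
  Lemma~\ref{l:curve} and set $\sA := \sB(-M)$, so that
  $\chi(\sA) = 4c - 2M \cdot Z = 4\epsilon$. The action map
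  $\HH_Z^{\mathrm{op}} \to \mathcal{E}\!\mathit{nd}(\sA)$ is an isomorphism,
  because on each fibre it is a homomorphism between simple algebras of
  dimension $4$. By Morita equivalence, we have
  $\sF \otimes \sO_Z \cong \sW \otimes \sA$ for a vector bundle $\sW$ of rank
  $2$, and the $\HH_X$-linear maps $\sF \to \sA$ are the sections of $\sW^*$.
  Comparing degrees gives $-2G \cdot Z = 2 \deg \sW + 2 \deg \sA$. The
  Riemann--Roch Theorem now yields
  \[
    \chi(\sW^*) = \chi(\sA) + G \cdot Z = 4 \epsilon + G \cdot Z > 0 \, .
  \]
  Hence, there is a nonzero $\HH_X$-linear map $\phi \colon \sF \to \sA$. Let
  $\sF'$ be its kernel. The quotient $H^0(\sF(M))/H^0(\sF'(M))$ embeds in
  $H^0(\sB)$, which has dimension $c$ over $\HH$.

  It remains to compute the norm of $\sF'$ at a point $x$ in $Z$. Let $z$ be a
  local equation for $Z$ and write $\sF_x = u \, \HH_{X,x}$. The image of
  $\phi_x$ is a nonzero submodule of $\sA_x$, so it is projective over the
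  matrix algebra $\HH_{Z,x}$ and has rank $2$ over $\sO_{Z,x}$. The kernel of
  $\alpha \mapsto \phi(u\alpha)$ on $\HH_{Z,x}$ is therefore generated by an
  idempotent with norm $0$ and trace $1$. Lift it to $v \in \HH_{X,x}$. As $z$
  divides $\Nm(v)$ and $\Nm(v+z) \equiv \Nm(v) + z \pmod{z^2}$, we may replace
  $v$ by $v+z$ if necessary and assume that $\Nm(v)/z$ is a unit. The ideal
  $v \, \HH_{X,x}$ then contains $z$, so $\sF'_x = uv \, \HH_{X,x}$. Since
  $\Nm(uv)$ is a local equation for $G+Z$, the proof is complete.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonnegative Multipliers on Surfaces}
\label{s:main}

\noindent
In this section, we prove the transfer theorem and compare it with
inequality~\eqref{e:old}. We will repeatedly use the following compactness
principle. A sum of squares of sections of a divisor $L$ needs at most
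$h^0(X,L)$ summands. Because real points are Zariski dense, evaluation at
finitely many of them shows that the summands stay bounded when the sum does.
Hence, the cone of sums of squares is closed. By scaling multipliers to have
unit length, it follows that the set of sections having a multiplier in
$H^0(X,2E)$ is closed as well.

\begin{theorem}
  \label{t:main}
  Let $D$ be a big and nef divisor on a surface $X$, and assume that $X$ is
  normal or that $D$ is free. Let $E$ be any divisor and let
  $V \subseteq H^0(X,D+E)$ be a nonzero linear subspace satisfying
  \[
    \dim V \geq D \cdot (D+E) + 2 \, .
  \]
  For every nonzero nonnegative $f \in H^0(X,2D)$, there exist a nonzero
  $g \in H^0(X,2E)$ and $a_0, a_1, a_2, a_3 \in V$ such that
  $fg = a_0^2 + a_1^2 + a_2^2 + a_3^2$. In particular, $E$ supports
  multipliers for $D$.
\end{theorem}

\begin{proof}
  Choose a resolution $\pi \colon X' \to X$ over $\RR$ such that every prime
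  component of the divisor $G$ of $\pi^* f$ is nonsingular. A component with a
  real point has even multiplicity, since otherwise $\pi^* f$ would change
  sign across it. Hence, $G$ is a sum of blocks, with repetitions allowed.

  We first order these blocks, using the well-known numerical connectedness of
  big and nef divisors. If $G = G' + G''$ with $G'$ and $G''$ nonzero and
  effective, then $G' \cdot G'' > 0$. Indeed, if $G' \cdot G'' \leq 0$, then
  $(G')^2 \geq G \cdot G' \geq 0$ and $(G'')^2 \geq G \cdot G'' \geq 0$, and
  one of these squares is positive because $G^2 > 0$. The Hodge Index Theorem
  then gives $G' \cdot G'' > 0$, which is a contradiction. Choosing one block
  at a time, we can therefore write $G = B_1 + B_2 + \dotsb + B_r$ with
  \[
    (B_1 + \dotsb + B_{i-1}) \cdot B_i > 0
    \qquad \text{for all $2 \leq i \leq r$.}
  \]

  Write $\pi^*(D+E) = M + F$, where $F$ is the fixed divisor of $\pi^* V$, and
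  regard $V$ as a subspace of $H^0(X',M)$. The divisor $M$ is nef and, because
  $D$ is nef, we have $M \cdot \pi^* D \leq D \cdot (D+E)$. Starting from
  $\HH_{X'}$, which has norm $0$, apply Proposition~\ref{p:step} to
  $B_1, \dotsc, B_r$ in turn. Only the first step has $\epsilon = 1$. We
  obtain an ideal $\sF$ having norm $G$ such that the codimension over $\HH$
  of $H^0(\sF(M))$ in $H^0(X',M) \otimes \HH$ is at most
  \[
    \tfrac{1}{2} M \cdot G + 1 \leq D \cdot (D+E) + 1
    < \dim_{\HH} (V \otimes \HH) \, .
  \]
  Consequently, there is a nonzero $a \in V \otimes \HH$ such that $\pi^* f$
  divides $\pi^* \Nm(a)$. The section $\Nm(a)$ is nonzero because real points
  are Zariski dense. When $X$ is normal, the quotient $g := \Nm(a)/f$ lies in
  $H^0(X',2\pi^*E) = H^0(X,2E)$, and we are done.

  When $D$ is free, the positive sections of $2D$ form an open set whose
  closure contains $f$. By the Bertini
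  Theorem~\cite[Th\'eor\`eme~6.3]{Jou}, the section $f$ is a limit of positive
  sections $f_n$ having reduced zero schemes. The previous paragraph provides
  $a_n \in V \otimes \HH$ of unit length such that $\Nm(a_n)$ vanishes on the
  zero set of $f_n$, so $\Nm(a_n) \in f_n \cdot H^0(X,2E)$. These subspaces
  converge to $f \cdot H^0(X,2E)$. Any limit point $a$ of the sequence $a_n$
  thus satisfies $0 \neq \Nm(a) \in f \cdot H^0(X,2E)$.
\end{proof}

On a nonsingular surface, the hypothesis can be checked numerically.

\begin{corollary}
  \label{c:num}
  Let $X$ be nonsingular, let $D$ be big and nef, and let $E$ be a divisor
  with $D \cdot (D+E) \geq 0$ and $h^2(X,D+E) = 0$. Either of the equivalent
  inequalities
  \[
    \chi(E) - \chi(-D) \geq 2 - \chi(\sO_X)
    \quad \text{or} \quad
    E^2 - D^2 \geq K_X \cdot (D+E) + 4 - 2\chi(\sO_X)
  \]
  implies that $E$ supports multipliers for $D$.
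\end{corollary}

\begin{proof}
  We have $h^0(X,D+E) \geq \chi(D+E)$, and the Riemann--Roch Theorem gives
  \begin{align*}
    \chi(D+E) - D \cdot (D+E)
    &= \chi(E) - \chi(-D) + \chi(\sO_X) \\
    &= \tfrac{1}{2} \bigl( E^2 - D^2 - K_X \cdot (D+E) \bigr) + \chi(\sO_X) \, .
  \end{align*}
  Apply Theorem~\ref{t:main} with $V = H^0(X,D+E)$.
\end{proof}

\begin{remark}
  \label{r:old}
  Assume the hypotheses of \cite[Theorem~4.2]{BSSV} and $D^2 > 0$. Set
  $L := D+E$ and let $Y$ be a general member of $|2D|$. It is geometrically
  integral, and $L$ embeds it in $\PP^n$ where $n + 1 := h^0(Y,L)$. The
  vanishing hypotheses give $n+1 = h^0(X,L) + h^1(X,E-D)$ and identify the
  numerator in \eqref{e:old} with $\delta := h^0(Y,2L) - h^0(Y,L)$. Hence,
  \eqref{e:old} yields $\delta \leq 2h^0(X,L) - 4 \leq 2n-2$. A general
  hyperplane section of $Y$ consists of $2D \cdot L$ points in linearly
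  general position in $\PP^{n-1}$, so it imposes at least
  $\min(2D \cdot L, 2n-1)$ conditions on quadrics; see
  \cite[\S\S III.1--2]{ACGH}. As $\delta$ is at least this number, we deduce
  that $2D \cdot L \leq \delta \leq 2h^0(X,L) - 4$. This is the hypothesis of
  Theorem~\ref{t:main}.
\end{remark}

\begin{example}
  Bigness cannot be omitted from Theorem~\ref{t:main}. As in
  \cite[\S4]{BSSV}, project a sphere in $\PP^3$ from a real line that misses
  it, and blow up the two conjugate base points. The fibre class $D$ satisfies
  $h^0(D) = 2 = D^2 + 2$, and the real points map onto a proper interval in
  $\PP^1(\RR)$. An indefinite binary quadratic form that is nonnegative on
  this interval shows that $E = 0$ does not support multipliers for $D$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications to Toric Surfaces}
\label{s:toric}

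\noindent
We now specialize to Laurent polynomials and show that Theorem~\ref{t:main} is
sharp. A lattice polytope $Q$ \emph{supports multipliers} for $P$ if, for
every nonnegative Laurent polynomial $f$ with support in $2P$, there is a
nonzero $g$ with support in $2Q$ such that $fg$ is a sum of squares of Laurent
polynomials. The latter automatically have support in $P+Q$.

\begin{theorem}
  \label{t:toric}
  Let $P$ and $Q$ be lattice polytopes in $\RR^2$ with $\dim P = 2$. If
  $\#Q > \#P^{\circ}$, then $Q$ supports multipliers for $P$. If
  $Q \subset P^{\circ}$, then $Q$ does not support multipliers for $P$.
\end{theorem}

When $Q$ is the convex hull of the interior lattice points of $P$, we have
$\#Q = \#P^{\circ}$, so the two parts differ by a single lattice point. The
second part rests on the next proposition. A \emph{solitary node} is a real
ordinary double point whose two branches are conjugate.

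\begin{proposition}
  \label{p:nodal}
  Let $X$ be a nonsingular surface with $h^1(\sO_X) = h^2(\sO_X) = 0$, and let
  $D$ be a free divisor with $-K_X \cdot D \geq 2$. Assume that $|D|$ contains
  a curve $C$ whose normalization is $\PP^1_{\RR}$ and whose singularities are
  all solitary nodes. Then some positive section of $2D$ has no multiplier in
  $H^0(X,2K_X+2D)$.
\end{proposition}

\begin{proof}
  Set $E := K_X + D$. Let $p$ be an equation for $C$, let $\Gamma$ be the set
  of nodes, let $\nu \colon \PP^1 \to C$ be the normalization, and set
  $\Delta := \nu^{-1}(\Gamma)$. The ideal of $\Gamma$ in $C$ is
  $\nu_* \sO(-\Delta)$. By adjunction, $\nu^* E - \Delta$ has degree $-2$.
  Since $h^0(X,K_X) = 0$, no nonzero section of $E$ vanishes on $\Gamma$. On
  the other hand, $\nu^* D - \Delta$ has degree $-K_X \cdot D - 2 \geq 0$, and
  $H^0(X,D)$ surjects onto $H^0(C,D)$. It follows that sections of $D$ take
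  arbitrary values on $\Gamma$, and that those vanishing on $\Gamma$ have no
  other common zero on $C$.

  The set $C(\RR) \setminus \Gamma$ is compact. Take the sum of the squares of
  a basis for the sections of $D$ vanishing on $\Gamma$, and subtract a small
  positive section. This gives $q \in H^0(X,2D)$ that is positive on
  $C(\RR) \setminus \Gamma$ and negative on $\Gamma$. Choose also
  $r \in H^0(X,D)$ that is nonzero at each node and has there the sign taken
  by $p$ at nearby real points. For small $\delta > 0$, the section
  $p_{\delta} := p + \delta r$ has no real zero in a fixed neighbourhood of
  $\Gamma$, so $q$ is positive at all real zeros of $p_{\delta}$. By
  compactness, $p_{\delta}^2 + \epsilon q$ is positive once $\epsilon > 0$ is
  small enough in terms of $\delta$. Fix a sequence of such pairs
  $(\delta,\epsilon)$ tending to $(0,0)$.

  Suppose that each of these sections has a multiplier $g \in H^0(X,2E)$,
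  which we scale to unit length. Fix a complement $T$ to $p \cdot H^0(X,E)$ in
  $H^0(X,D+E)$. It is also a complement to $p_{\delta} \cdot H^0(X,E)$ for
  small $\delta$, so we may write
  \begin{equation}
    \label{e:limit}
    (p_{\delta}^2 + \epsilon q) \, g
    = \sum\nolimits_{i} \bigl( p_{\delta} \, b_i + \sqrt{\epsilon} \, t_i \bigr)^2
  \end{equation}
  with $b_i \in H^0(X,E)$, $t_i \in T$, and a fixed number of summands. The
  left side is bounded, so the $b_i$ are bounded. To bound the $t_i$, choose
  finitely many nonsingular real points of $C$ such that evaluation at them is
  injective on $T$. These points deform continuously to real zeros of
  $p_{\delta}$, where \eqref{e:limit} reads $qg = \sum_i t_i^2$. Hence, the
  $t_i$ are bounded too.

  Pass to a convergent subsequence and keep the same names for the limits.
  Equation~\eqref{e:limit} gives $g = \sum_i b_i^2$. It also shows that
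  $p_{\delta}$ divides $qg - \sum_i t_i^2$ along the sequence, so $p$ divides
  the limit. At each node, we thus have $q \sum_i b_i^2 = \sum_i t_i^2$ with
  $q < 0$. Every $b_i$ therefore vanishes on $\Gamma$, which forces $b_i = 0$.
  This contradicts $g \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:toric}]
  Let $X$ be a nonsingular projective toric surface whose fan refines the
  normal fan of $P+Q$. The polytopes $P$ and $Q$ define free divisors $D$ and
  $E$, and $D$ is big. As the real torus is dense in $X(\RR)$, nonnegative
  Laurent polynomials with support in $2P$ are the nonnegative sections of
  $2D$. We have $h^2(D+E) = 0$, $\chi(\sO_X) = 1$, $\chi(E) = \#Q$, and, by
  Ehrhart reciprocity, $\chi(-D) = \#P^{\circ}$. The first part now follows
  from Corollary~\ref{c:num}.

  For the second part, we use rational Harnack curves: every lattice polygon
  $P$ is the Newton polygon of a curve, birationally parametrized by
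  $\PP^1_{\RR}$, whose closure in the toric surface of $P$ has only solitary
  nodes as singularities; see \cite{KO} for the plane and \cite[\S3.1]{Ola} in
  general. This curve avoids the torus-fixed points, so it lifts
  isomorphically to a member of $|D|$. The number $-K_X \cdot D$ counts the
  lattice points on the boundary of $P$ and is at least $3$. When
  $Q \subset P^{\circ}$, every Laurent polynomial with support in $2Q$ is a
  section of $2K_X + 2D$, so Proposition~\ref{p:nodal} applies.
\end{proof}

\begin{corollary}
  \label{c:hilbert}
  For $d \geq 3$, all nonnegative ternary forms of degree $2d$ have a
  multiplier of degree $2e$ if and only if $e \geq d-2$. The positive forms
  with no multiplier of degree $2d-6$ form a nonempty open set.
\end{corollary}

\begin{proof}
  The first part of Theorem~\ref{t:toric} applies when
  $\binom{e+2}{2} > \binom{d-1}{2}$. Proposition~\ref{p:nodal}, applied to a
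  rational Harnack curve of degree $d$, gives a positive form with no
  multiplier of degree $2d-6$, and hence none of smaller degree. Openness
  follows from the compactness principle in Section~\ref{s:main}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Asymptotic Multiplier Bounds}
\label{s:vol}

\noindent
This section proves that volume decides the existence of a transfer on any
nonsingular surface $X$. We start by shrinking the forms from
Corollary~\ref{c:hilbert} into prescribed points of $X$, in the spirit of
Viro's patchworking. In the limit, multipliers must vanish to high order at
these points.

\begin{lemma}
  \label{l:glue}
  Let $\pi$ be the blow-up of $X$ at distinct real points $x_1, \dotsc, x_n$,
  with total exceptional divisor $\Xi$. Fix an integer $\mu \geq 3$ and a
  divisor $L$ on $X$ such that $\pi^* L - \mu \Xi$ is free and
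  \[
    h^1\bigl( \pi^* L - (\mu+1) \Xi \bigr) = h^1( 2\pi^* L - 2\mu \Xi ) = 0 \, .
  \]
  Let $D$ be a divisor such that $D - L$ has a section $s$ vanishing at none
  of the $x_i$. If $E$ supports multipliers for $D$, then some nonzero section
  of $2E$ has order at least $2\mu - 5$ at every $x_i$.
\end{lemma}

\begin{proof}
  Near each $x_i$, fix real analytic coordinates $\xi = (\xi_1,\xi_2)$ and
  trivializations of $L$, $D$, and $E$. The vanishing hypotheses allow us to
  prescribe, at all the $x_i$ simultaneously, the Taylor expansion of a
  section of $L$ through degree $\mu$ and that of a section of $2L$ through
  degree $2\mu-1$.

  By Corollary~\ref{c:hilbert}, there is a positive ternary form
  $F(\xi,t) = \sum_{j=0}^{2\mu} t^{2\mu-j} F_j(\xi)$ of degree $2\mu$ with no
  multiplier of degree $2\mu-6$. Write the binary form $F_{2\mu}$ as
  $\phi^2 + \psi^2$. Choose $u, v \in H^0(X,L)$ that agree with $\phi$ and
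  $\psi$ through degree $\mu$ at each $x_i$. For $j < 2\mu$, choose
  $w_j \in H^0(X,2L)$ that agrees with $F_j$ through degree $2\mu-1$ at each
  $x_i$. Let $\sigma \in H^0(X,2L)$ be the sum of the squares of a basis for
  $H^0(\pi^* L - \mu \Xi)$; it is positive away from the $x_i$. For
  $\eta > 0$, set
  \[
    f_t := u^2 + v^2 + \eta \sigma + \sum_{j < 2\mu} t^{2\mu-j} w_j \, .
  \]
  Near $x_i$, we have $f_t(\xi) = F^{(i)}(\xi,t) + O(|(\xi,t)|^{2\mu+1})$,
  where $F^{(i)} - F$ is the part of $\eta \sigma$ having degree $2\mu$. Fix
  $\eta$ so small that no $F^{(i)}$ has a multiplier of degree $2\mu-6$. Since
  $F^{(i)}$ is positive, $f_t$ is positive on a fixed neighbourhood of $x_i$
  for all small $t > 0$. Since $f_0$ is positive outside these neighbourhoods,
  $f_t$ is positive on $X(\RR)$ for all small $t > 0$.

  By hypothesis, there are identities $s^2 f_t \, g_t = \sum_k a_{k,t}^2$ with
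  $g_t \in H^0(X,2E)$ of unit length and a fixed number of summands. Along a
  sequence $t \to 0$, the $g_t$ converge to a nonzero section $g$. Fix $i$ and
  let $m$ be the order of $g$ at $x_i$.

  Choose a basis $(y_{\alpha})$ for $H^0(X,2E)$ whose lowest-order homogeneous
  parts $\widehat{y}_{\alpha}$ at $x_i$ are linearly independent, and set
  $m_{\alpha} := \deg \widehat{y}_{\alpha}$. The functions
  $t^{-m_{\alpha}} y_{\alpha}(t\xi)$ converge to $\widehat{y}_{\alpha}$
  uniformly on the unit disc. Write $g_t = \sum c_{\alpha}(t) y_{\alpha}$ and
  set $\rho(t) := \max |c_{\alpha}(t)| \, t^{m_{\alpha}}$. Along a
  subsequence, $g_t(t\xi)/\rho(t)$ converges to a nonzero polynomial
  $\widehat{g}$. Some $c_{\alpha}(t)$ with $m_{\alpha} = m$ has a nonzero
  limit, so $t^m/\rho(t)$ is bounded and $\deg \widehat{g} \leq m$.

  The functions $a_{k,t}(t\xi)/(t^{\mu} \sqrt{\rho(t)})$ are bounded on the
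  unit disc, because the sum of their squares converges to
  $s(x_i)^2 F^{(i)}(\xi,1) \, \widehat{g}(\xi)$. Their coefficients in the
  analogous rescaled basis of $H^0(X,D+E)$ are then bounded, so they converge
  to polynomials along a further subsequence. Thus,
  $F^{(i)}(\xi,1) \, \widehat{g}(\xi)$ is a sum of squares of polynomials. If
  $m \leq 2\mu-6$, homogenizing would give a multiplier of degree $2\mu-6$ for
  $F^{(i)}$. We conclude that $m \geq 2\mu-5$.
\end{proof}

We need three facts about divisors on a nonsingular surface.
\begin{enumerate}
\item[(a)] A big divisor $D$ has a Zariski decomposition $D = D_{+} + D_{-}$
  into a nef $\QQ$-divisor and an effective $\QQ$-divisor. We have
  $\vol(D) = D_{+}^2$, and every member of $|mD|$ contains $mD_{-}$; see
  \cite[\S2.3.E]{Laz}. Being unique, this decomposition is defined over $\RR$.
  For $H$ ample and rational numbers $0 < \delta \ll \epsilon \ll 1$, the
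  $\QQ$-divisor $A = (1-\epsilon) D_{+} + \delta H$ is ample, $D - A$ is big,
  and $A^2$ is as close to $\vol(D)$ as we wish.
\item[(b)] By Kodaira's Lemma~\cite[\S2.2.A]{Laz}, some multiple of a big
  divisor $D$ is the sum of an ample divisor and an effective divisor. Hence,
  there is a curve such that, for any fixed divisor $R$ and all large $j$, the
  sections of $jD + R$ have no common zero outside this curve.
\item[(c)] K\"uchle~\cite{Kuc} proved that, if $A$ is ample, $a \geq 3$ is an
  integer, and $a^2 A^2 > n$, then $a \pi^* A - \Xi$ is ample on the blow-up
  at $n$ general points. Since ampleness is a Zariski-open condition, we may
  take these points to be real and outside any given curve.
\end{enumerate}

\begin{theorem}
  \label{t:vol}
  Let $D$ and $E$ be big divisors on a nonsingular surface $X$ with
  $\vol(D) \neq \vol(E)$. For all sufficiently large integers $m$, the divisor
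  $mE$ supports multipliers for $mD$ if and only if $\vol(E) > \vol(D)$.
\end{theorem}

\begin{proof}
  Suppose that $\vol(E) > \vol(D)$. By (a), there are a positive integer $q$
  and an ample divisor $A$ such that $qE - A$ is big and $A^2 > q^2 \vol(D)$.
  The fractional part of $mD_{-}$ takes finitely many values, so there is a
  very ample divisor $H$ such that
  $D_m := mD - \lfloor mD_{-} \rfloor + H$ is ample for all $m$. Set
  $E_m := \lfloor m/q \rfloor A$. We have
  \[
    E_m^2 - D_m^2 = m^2 \bigl( A^2/q^2 - \vol(D) \bigr) + O(m) \, ,
  \]
  whereas $K_X \cdot (D_m + E_m) = O(m)$ and $h^2(D_m+E_m) = 0$ for large $m$.
  By Corollary~\ref{c:num}, $E_m$ supports multipliers for $D_m$ when $m$ is
  large. Any nonzero nonnegative section of $2mD$ has the form $f = s^2 f_1$,
  where $s$ defines $\lfloor mD_{-} \rfloor$, and $f_1$ is nonnegative because
  $X$ is nonsingular. For a nonzero section $h$ of $H$, the product $h^2 f_1$
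  has a multiplier $g \in H^0(X,2E_m)$. By (b), the divisor $mE - E_m - H$ has
  a nonzero section $h'$ for large $m$, and $(hh')^2 g \in H^0(X,2mE)$ is a
  multiplier for $f$.

  Suppose that $\vol(E) < \vol(D)$. By (a), there are a positive integer $q$
  and ample divisors $A$ and $B$ such that $qD - A$ is big, $B - qE_{+}$ is
  ample, and $B^2 < A^2$. For an integer $a \geq 3$, set $n := a^2 A^2 - 1$
  and let $b \geq 3$ be the least integer with $b^2 B^2 > n$. As
  $a \to \infty$, the ratio $ab B^2/n$ tends to $\sqrt{B^2/A^2} < 1$. Fix $a$
  such that
  \begin{equation}
    \label{e:ab}
    ab \, B^2 < n \, .
  \end{equation}
  By (c), there are real points $x_1, \dotsc, x_n$, outside $E_{-}$ and
  outside the curve that (b) attaches to $qD - A$, for which both
  $a \pi^* A - \Xi$ and $b \pi^* B - \Xi$ are ample.

  Write $m = \mu a q + r$ with $0 \leq r < aq$, and set $L := \mu a A$. For
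  large $m$, Serre's theorems give the hypotheses on $L$ in
  Lemma~\ref{l:glue}, and (b) gives a section of $mD - L = \mu a (qD-A) + rD$
  vanishing at none of the $x_i$. If $mE$ supports multipliers for $mD$, then
  the lemma produces a member $G$ of $|2mE|$ with multiplicity at least
  $2\mu-5$ at each $x_i$. The effective $\QQ$-divisor $G - 2mE_{-}$ has the
  same multiplicities and is numerically equivalent to $2mE_{+}$. Intersecting
  its strict transform with $b \pi^* B - \Xi$ yields
  \[
    n(2\mu-5) \leq 2mb \, E_{+} \cdot B \leq \frac{2mb}{q} B^2
    \leq 2(\mu+1) \, ab \, B^2 \, .
  \]
  By \eqref{e:ab}, this fails for all sufficiently large $m$.
\end{proof}

\begin{example}
  For lattice polygons $P$ and $Q$ with different areas and all large $m$, the
  polygon $mQ$ supports multipliers for $mP$ exactly when $Q$ has the larger
  area. The shapes and the relative position of the polygons play no role.
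\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications to Ternary Forms}
\label{s:sos}

\noindent
In this final section, we use the subspace $V$ in Theorem~\ref{t:main} to
construct sum-of-squares multipliers. A functional that is positive on squares
has a representation on a finite scheme with few negative directions, and we
choose $V$ to avoid them.

Let $S := \RR[x_0,x_1,x_2]$. We call $\ell \in S_{2e}^*$ \emph{positive
  definite} or \emph{semidefinite} if the quadratic form
$b \mapsto \ell(b^2)$ on $S_e$ is so, and the \emph{radical} of $\ell$ is the
kernel of this quadratic form. For a finite real subscheme $\Gamma$ of
$\PP^2$, set $R_{\Gamma} := H^0(\sO_{\Gamma})$. We restrict forms to $\Gamma$
by dehomogenizing with respect to a real linear form having no zero on
$\Gamma$. Evaluation at a point $y$ is denoted by $\ev_y$.

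\begin{definition}
  A functional $\ell \in S_{2e}^*$ has \emph{defect at most $n$} if it is the
  sum of a nonnegative combination of evaluations at real points and the
  pullback of a linear map $\lambda \colon R_{\Gamma} \to \RR$, for some
  $\Gamma$, such that the quadratic form $u \mapsto \lambda(u^2)$ on
  $R_{\Gamma}$ has at most $n$ negative eigenvalues.
\end{definition}

Our first lemma is itself an application of Theorem~\ref{t:main}.

\begin{lemma}
  \label{l:zero}
  Let $m \geq 1$, let $\ell \in S_{2m}^*$ be positive definite, and let $p$ be
  a real point. The form $b \in S_m$ determined by $\ell(bb') = b'(p)$ for all
  $b' \in S_m$ has a real zero in $\PP^2$.
\end{lemma}

\begin{proof}
  Otherwise, $m$ is even and $b$ is positive, because $b(p) = \ell(b^2) > 0$.
  The space $V$ of forms of degree $m$ vanishing at $p$ has dimension
  $m(m+3)/2 \geq m^2/2 + 2$. Theorem~\ref{t:main} gives a nonzero $g \in S_m$
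  with $bg = \sum_i a_i^2$ and $a_i \in V$. Then $g(p) = 0$, which contradicts
  $g(p) = \ell(bg) > 0$.
\end{proof}

\begin{proposition}
  \label{p:defect}
  For $e \geq 4$, every positive-definite $\ell \in S_{2e}^*$ is a limit of
  functionals having defect at most $\binom{e-1}{2} - 1$.
\end{proposition}

\begin{proof}
  Set $\gamma := \binom{e-1}{2}$ and $r := \binom{e+2}{2} - 2$, so that
  $r + \gamma = e^2$. The set of limits in question is closed and is stable
  under adding nonnegative multiples of real evaluations. We are therefore
  free to subtract such multiples and to make arbitrarily small perturbations.

  \emph{Step 1: reduction to a complete intersection.} Fix a real point $p_1$
  and let $b_1$ be the associated form in Lemma~\ref{l:zero}. For $b_1'$ near
  $b_1$, the equations $\ell'(b_1' b) = b(p_1)$, with $b$ in a basis of $S_e$,
  are independent linear conditions on $\ell'$, so they have a solution near
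  $\ell$. Hence, we may assume that $b_1$ defines a nonsingular curve. By
  Lemma~\ref{l:zero}, this curve has a real point $p_2$. The functional
  $\ell - \ev_{p_1}/b_1(p_1)$ is semidefinite with radical
  $\langle b_1 \rangle$. Since $\ev_{p_2}$ is defined on
  $S_e/\langle b_1 \rangle$, subtracting a suitable positive multiple of it
  gives a semidefinite $\ell_2$ with a $2$-dimensional radical
  $\langle b_1, b_2 \rangle$.

  The forms $b_1$ and $b_2$ are coprime, so the subspace
  $b_1 S_e + b_2 S_e$ varies continuously with $b_2$. Perturbing $b_2$ and
  $\ell_2$ together, we may assume, by the General Position
  Theorem~\cite[p.~109]{ACGH}, that $b_1$ and $b_2$ cut out a set $\Gamma$ of
  $e^2$ distinct complex points, any $r$ of which impose independent
  conditions on forms of degree $e$. As $\ell_2$ annihilates the ideal of
  $\Gamma$, we have $\ell_2 = \sum_{y \in \Gamma} w_y \ev_y$ for some
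  $w \in R_{\Gamma}$. The bilinear form
  $\beta(u,v) := \sum_y w_y u(y) v(y)$ on $R_{\Gamma}$ is positive definite on
  the image $U$ of $S_e$, which has dimension $r$. Because $r > e^2/2$ and a
  conjugate pair contributes at most one positive eigenvalue, $\Gamma$
  contains a real point $p$. Choose $b_3 \in S_e$ with $\beta(b_3,u) = u(p)$
  for all $u \in U$.

  By perturbing $w$, we may assume that neither $w$ nor $b_3$ has a zero on
  $\Gamma$. Indeed, $b_3(y)$ is a rational function of $w \in \CC^{\Gamma}$,
  and it suffices to see that this function is nonzero. Choose a subset
  $\Gamma_0$ of $r+1$ points containing $p$ and $y$. Its evaluations on $U$
  satisfy a unique relation $\sum_{z} \kappa_z \ev_z = 0$, and every
  $\kappa_z$ is nonzero. Take $w_z = \kappa_z^2$ on $\Gamma_0$ and $w_z = 0$
  elsewhere. The map $u \mapsto (\kappa_z u(z))_{z}$ identifies
  $U \otimes \CC$ with the sum-zero hyperplane in $\CC^{r+1}$, equipped with
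  the standard bilinear form. For this $w$, we find that
  $\kappa_p \kappa_y b_3(y) = \delta_{y,p} - \frac{1}{r+1} \neq 0$.

  The form $\beta$ has at most $e^2 - r = \gamma$ negative eigenvalues. If it
  has fewer, then we are done. We may thus assume that $\beta$ is negative
  definite on the orthogonal complement $U^{\perp}$.

  \emph{Step 2: a real zero from the dual functional.} The functional
  $\ell_3 := \ell_2 - \ev_p/b_3(p)$ is semidefinite with radical
  $\langle b_1, b_2, b_3 \rangle$. These three forms have no common complex
  zero, so $S/(b_1,b_2,b_3)$ is an Artinian Gorenstein ring with socle degree
  $3e-3$. Let $\rho$ be a nonzero functional on $S_{3e-3}$ annihilating this
  ideal. By Gorenstein duality, there is a nonzero $h \in S_{e-3}$ such that
  $\ell_3(q) = \rho(hq)$ for all $q \in S_{2e}$. We claim that $h$ has a real
  zero.

  The Cayley--Bacharach Theorem~\cite{EGH} says that the evaluations at
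  $\Gamma$ are independent in degrees at least $2e-2$, and that in degree
  $2e-3$ they satisfy a unique relation, all of whose coefficients are
  nonzero. Write $\rho = \sum_y \rho_y \ev_y$ and set $c_y := \rho_y b_3(y)$.
  Then $\sum_y c_y \ev_y$ is this relation, and comparing the two expressions
  for $\ell_3$ gives
  \begin{equation}
    \label{e:weights}
    c_y \, h(y) = w_y \, b_3(y) - \delta_{y,p} \, .
  \end{equation}
  The map $h' \mapsto c h'/w$ from $S_{e-3}$ to $R_{\Gamma}$ is injective and
  has image in $U^{\perp}$. It follows that the functional
  $\ell^{\vee} := -\sum_y (c_y^2/w_y) \ev_y$ on $S_{2e-6}$ is positive
  definite. For all $h' \in S_{e-3}$, equation~\eqref{e:weights} yields
  \[
    \ell^{\vee}(hh')
    = -\sum_{y} c_y \, b_3(y) \, h'(y) + \frac{c_p}{w_p} h'(p)
    = \frac{c_p}{w_p} h'(p) \, .
  \]
  Since $e - 3 \geq 1$, Lemma~\ref{l:zero} shows that $h$ has a real zero $z$.

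  \emph{Step 3: a shorter scheme.} Choose a basis $b_1', b_2', b_3'$ for the
  radical of $\ell_3$ with $b_1'(z) = b_2'(z) = 0$. The saturated ideal
  $(b_1',b_2')$ defines a scheme $\Gamma'$ of length $e^2$, on which $b_3'$ is
  a unit and $h$ is not. The annihilator of $h$ in $R_{\Gamma'}$ therefore
  defines a subscheme $\Gamma''$ of length at most $e^2 - 1$. If
  $q \in S_{2e}$ vanishes on $\Gamma''$, then $hq \in (b_1',b_2')$ and
  $\ell_3(q) = 0$. Hence, $\ell_3$ is the pullback of a linear map $\lambda$
  on $R_{\Gamma''}$, and $\Gamma''$ is nonempty. A form of degree $e$
  vanishing on $\Gamma''$ lies in the radical of $\ell_3$, and so lies in
  $\langle b_1', b_2' \rangle$. The image of $S_e$ in $R_{\Gamma''}$ is thus
  an $r$-dimensional subspace on which $\lambda(u^2) \geq 0$. We conclude that
  this quadratic form has at most $e^2 - 1 - r = \gamma - 1$ negative
  eigenvalues.
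\end{proof}

\begin{theorem}
  \label{t:sos}
  If $d \geq 3$, $e \geq 4$, and $3e \geq \binom{d-1}{2}$, then every
  nonnegative ternary form of degree $2d$ has a sum-of-squares multiplier of
  degree $2e$. For ternary forms of degrees $12$ and $14$, the optimal degrees
  of sum-of-squares multipliers are $8$ and $10$ respectively.
\end{theorem}

\begin{proof}
  We claim that, for every nonnegative $f \in S_{2d}$ and every
  positive-definite $\ell \in S_{2e}^*$, some multiplier $g \in S_{2e}$ for
  $f$ satisfies $\ell(g) \geq 0$. By the compactness principle, this is a
  closed condition on $(f,\ell)$. Using Proposition~\ref{p:defect}, we may
  assume that $\ell$ has defect at most $\binom{e-1}{2} - 1$, as witnessed by
  $\lambda \colon R_{\Gamma} \to \RR$. We may then assume that $f$ is positive
  and has no zero on $\Gamma$. It is a nonzero square in every residue field
  of the Artinian ring $R_{\Gamma}$, so $f = \phi^2$ for a unit
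  $\phi \in R_{\Gamma}$.

  Choose a subspace $W \subseteq R_{\Gamma}$ of codimension at most
  $\binom{e-1}{2} - 1$ on which $\lambda(u^2) \geq 0$, and set
  $V := \{ a \in S_{d+e} \mid a/\phi \in W \}$. We have
  \begin{align*}
    \dim V &\geq \binom{d+e+2}{2} - \binom{e-1}{2} + 1 \\
    &= d(d+e) + 2 + 3e - \binom{d-1}{2} \geq d(d+e) + 2 \, .
  \end{align*}
  Theorem~\ref{t:main} gives a nonzero $g$ with $fg = \sum_i a_i^2$ and
  $a_i \in V$. Since $g$ is nonnegative, we obtain
  $\ell(g) \geq \lambda(g) = \sum_i \lambda\bigl( (a_i/\phi)^2 \bigr) \geq 0$,
  which proves the claim.

  For a nonzero nonnegative $f$, the multipliers in $S_{2e}$ together with $0$
  form a closed convex cone containing no lines, and so do the sums of
  squares. If these cones met only at $0$, some functional would be positive
  on all nonzero sums of squares and negative on all multipliers. This
  contradicts the claim, so $f$ has a sum-of-squares multiplier.

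  The hypotheses hold for $(d,e) = (6,4)$ and $(d,e) = (7,5)$. In both cases
  $e = d-2$, which cannot be lowered by Corollary~\ref{c:hilbert} or by
  \cite[Theorem~1.2]{BSV}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
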